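\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Nn}{\mathcal N_n}
\newcommand{\Tn}{\mathcal T_n}
\newcommand{\Gl}{\mathscr G(\bm u)}
\newcommand{\Ad}{\mathscr A(\bm u)}
\newcommand{\Pp}{\mathcal P}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\eps}{\varepsilon}
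\newcommand{\der}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[RHB problems, global $tt^*$ metrics, and the Cecotti-Vafa set]
{Riemann-Hilbert-Birkhoff problems, global $tt^*$ metrics, and
connectedness of the Cecotti-Vafa set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first describe, in any rank and for distinct critical values, all the
massive solutions of the radial $tt^*$ equations which have no singularities.
Their Stokes matrices form a compact set, homeomorphic to an explicit
star-shaped set of Hermitian matrices. We then prove a conjecture made by
S.\,Cecotti and C.\,Vafa in 1993: the real unipotent upper triangular matrices
$S$ for which $S^{-1}S^T$ has all its eigenvalues on the unit circle form a
connected set. We also show that the Stokes matrix of a tame function, or of a
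quasi-homogeneous singularity, is joined to the identity by a path along which
the exponents of the monodromy grow linearly from zero to the spectral numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Nn$ be the group of real upper triangular $n\times n$ matrices with unit
diagonal. This paper is concerned with the topology of the set
\[
\Tn:=\{S\in\Nn\colon\text{ all eigenvalues of }S^{-1}S^T\text{ have modulus }1\}.
\]
It appears in the classification of massive $N=2$ theories proposed by
S.\,Cecotti and C.\,Vafa \cite{CV93}. There $S$ counts solitons, and it is the
Stokes matrix of a solution of the radial $tt^*$ equations \cite{CV91,Dub93}
\begin{equation}\label{tt}
r\frac{d}{dr}\Big(r\frac{dg}{dr}\,g^{-1}\Big)=4r^2\,[\,g\overline Ug^{-1},U\,],
\qquad U=\diag(u_1,\dots,u_n),
\end{equation}
for a positive Hermitian matrix $g(r)$ with $\overline g=g^{-1}$. In the
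language of singularity theory, $S$ is the Seifert matrix of a distinguished
basis of vanishing cycles, the $u_i$ are the critical values, and $S^{-1}S^T$
is the monodromy, up to sign.

\medskip
The eigenvalues $e^{-2\pi\ii\al_j}$ of $S^{-1}S^T$ give the spectral numbers
$\al_j$ of the theory only modulo integers. To recover the integer parts,
Cecotti and Vafa proposed to join $I$ to $S$ inside $\Tn$ and to follow the
eigenvalues. They conjectured that this is always possible, i.e.\ that
\emph{$\Tn$ is connected}, and they expected the procedure to return the true
spectrum of a Landau-Ginzburg model. See \cite[\S1]{BH20} for a mathematical
account.

\medskip
To our knowledge, both assertions have been established only in special cases.
For $n\leq3$ the set $\Tn$ can be described by hand. S.\,Balnojan and
C.\,Hertling \cite{BH20} made the procedure rigorous on two simplices in $\Tn$,
studied before by S.\,Horocholyn \cite{Hor17}, and they compared its outcome
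with the spectrum for singularities of chain type. They left the
connectedness of $\Tn$ open. The simplices come from the $tt^*$-Toda equations,
a cyclically symmetric reduction of \eqref{tt}. The global solutions of that
reduction are known by the work of M.\,Guest, A.\,Its and C.-S.\,Lin
\cite{GIL15} and of T.\,Mochizuki \cite{Moc13}, which extends the rank two case
\cite{MTW77}. With no symmetry assumption, positivity of $S+S^T$ is a
sufficient condition for global existence \cite{HSa11}.

\medskip
Our main result, Theorem \ref{thconn}, states that $\Tn$ is path connected for
every $n$. It rests on Theorem \ref{thglob}, which classifies the solutions of
\eqref{tt} defined for all $r>0$ and tending to $I$ at infinity. They are
parametrized homeomorphically by the exponent
$\xi=\lim_{r\to0}\log g/(2\log r)$. A purely imaginary Hermitian matrix $\xi$
occurs exactly when $U$ raises its eigenvalues by at most $1$. This condition
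survives the scaling $\xi\mapsto s\xi$ with $0\leq s\leq1$, and the scaling
provides the path sought by Cecotti and Vafa. In Corollaries \ref{corLG} and
\ref{corqh} we deduce that this path returns the true spectrum, for tame Morse
functions with distinct critical values and for all quasi-homogeneous isolated
singularities.

\medskip
The method is the one used by G.\,Cotti \cite{Cot21}, following X.\,Zhou
\cite{Zho89}, to prove the convergence of semisimple WDVV potentials. A family
of Riemann-Hilbert-Birkhoff (RHB) boundary value problems is regarded as a
family of Fredholm problems of index zero. Solvability is then an open
condition, it is decided by the homogeneous problem, and a uniqueness statement
identifies a given structure with the one produced by the RHB problem. We apply
this scheme to B.\,Dubrovin's RHB problem for \eqref{tt}, letting the Stokes
matrix itself vary. Openness is one half of a continuity method, whose other
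half is a convexity property of \eqref{tt}.

\medskip
Most points of $\Tn$ do not correspond to global solutions, so a second step is
needed. We deform the reflection representation attached to $S$ into a
variation of Hodge structure, by minimizing the energy of harmonic maps as in
the work of N.\,Hitchin and C.\,Simpson \cite{Hit87,Sim92}. At such a point the
homogeneous RHB problem has no non-zero solution. This vanishing lemma can be
viewed as a case of C.\,Sabbah's theorem on Fourier-Laplace transforms of
variations of Hodge structure \cite{Sab08}. We give a direct proof, modelled on
the massive wave functions with monodromy of \cite{SMJ79}. Likewise, the
bijection in Theorem \ref{thglob} is of Kobayashi-Hitchin type, as in
\cite{Sim90,Moc13}, but our proof uses only ordinary differential equations.

\medskip
\noindent{\bf Structure of the paper.} Section \ref{sec2} states the problem
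and collects the convexity properties of \eqref{tt}. In Section \ref{sec3} we
study the RHB problem, and use it to solve the Dirichlet problem for
\eqref{tt}. Global solutions are classified in Section \ref{sec4}. Section
\ref{sec5} contains the proof of the conjecture, and Section \ref{sec6} the
applications to spectral numbers.

\section{The Cecotti-Vafa problem and the radial $tt^*$ equations}\label{sec2}

\subsection{Stokes matrices and reflections}
For $S\in\Nn$ put $M(S):=S^{-1}S^T$.

\begin{prob}[\cite{CV93,BH20}]
Is $\Tn$ connected? If $S$ is the Stokes matrix of a Landau-Ginzburg model, can
its spectrum be reached by continuing the exponents of $M$ along a path in
$\Tn$ from $I$ to $S$?
\end{prob}

Let $(\cdot,\cdot)$ be the bilinear form on $\R^n$ whose Gram matrix in the
standard basis $e_1,\dots,e_n$ is $S+S^T$. Let $s_i(v):=v-(v,e_i)e_i$ be the
associated reflections. Coxeter's classical identity reads
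\begin{equation}\label{cox}
s_1\cdots s_n=-M(S).
\end{equation}
Hence the form is non-degenerate if and only if $s_1\cdots s_n$ fixes no
non-zero vector.

We call $S$ \emph{decomposable} if it becomes block diagonal, with at least two
blocks, after a permutation of the indices. If $S$ is indecomposable and the
form is non-degenerate, the $s_i$ act irreducibly on $\C^n$. Indeed, an
invariant subspace either contains $e_i$ or is orthogonal to it, and the same
alternative holds for $i$ and $j$ whenever $(e_i,e_j)\neq0$.

\subsection{Convexity of the $tt^*$ equations}
From now on $n\geq2$, and $\bm u\in\C^n$ satisfies
\begin{equation}\label{order}
\operatorname{Re}u_1<\dots<\operatorname{Re}u_n.
\end{equation}
For distinct $u_i$ this is achieved by a permutation and a rotation, which
preserve the form of \eqref{tt}. We put $x:=\log r$, and a dot stands for
$d/dx$.

Let $\|\cdot\|$ be the Hilbert-Schmidt norm. Positive Hermitian matrices form a
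simply connected symmetric space of non-positive curvature, for the metric
$|\dot g|=\|g^{-1/2}\dot gg^{-1/2}\|$. We denote its distance by $d$. The
function $d$ is geodesically convex in the pair of its arguments, and $\log$ is
$1$-Lipschitz, see \cite[Ch.\,6]{Bha07} and \cite[Part II]{BrH99}. Set
\[
\mathfrak p:=\ii\,\mathfrak{so}_n(\R),\qquad
X:=\exp\mathfrak p=\{g>0\colon\overline g=g^{-1}\}.
\]
The submanifold $X$ is totally geodesic, of dimension $n(n-1)/2=\dim\Nn$.
Define
\[
U_g:=g^{-1/2}Ug^{1/2},\qquad W(g):=\|U_g\|^2=\tr(g\overline Ug^{-1}U).
\]
Then $\grad W=[g\overline Ug^{-1},U]\,g$, while the covariant acceleration of a
curve is $\nabla\dot g=\frac d{dx}(\dot gg^{-1})\,g$. Thus \eqref{tt} becomes
\begin{equation}\label{newton}
\nabla\dot g=4e^{2x}\grad W(g).
\end{equation}

\begin{defn}
A solution of \eqref{newton} with values in $X$ is \emph{massive} if it is
defined on a half-line $[x_0,\infty)$ and tends to $I$ as $x\to+\infty$. It is
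\emph{global} if, in addition, it is defined on $\R$.
\end{defn}

\begin{lem}\label{lemW}$\quad$
\begin{enumerate}
\item The functions $W$ and $\log W$ are geodesically convex.
\item We have $|\grad W|\leq2W$. There exist $c,W_0>0$ such that
$|\grad W|\geq cW$ wherever $W\geq W_0$.
\item The function $W$ is proper on $X$.
\end{enumerate}
\end{lem}
\begin{proof}
Along a geodesic $g^{1/2}e^{ta}g^{1/2}$, the function $W$ is a sum of real
exponentials in $t$ with non-negative coefficients. This gives (1).

We have $|\grad W|=\|[U_g^*,U_g]\|\leq2W$. If the second part of (2) failed, a
sequence of matrices $U_g/\|U_g\|$ would converge to a normal nilpotent matrix
of norm $1$, which is impossible.

A bound on $W$ bounds the spectral projectors of $U_g$, since they are fixed
polynomials in $U_g$. Their squared norms are $g_{ii}(g^{-1})_{ii}=g_{ii}^2$.
Hence $g$ and $g^{-1}=\overline g$ are bounded, and (3) follows.
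\end{proof}

\begin{lem}\label{comp}
Let $g$ solve \eqref{newton}, let $k$ be a smooth curve in $X$, and put
$f:=d(g,k)$. In the sense of distributions:
\begin{enumerate}
\item $\ddot f\geq-|\nabla\dot k-4e^{2x}\grad W(k)|$;
\item if $k$ is a geodesic, then also $\ddot f\geq-|\nabla\dot g|$.
\end{enumerate}
In particular, the distance between two massive solutions is convex and
non-increasing.
\end{lem}
\begin{proof}
Where $f>0$, let $\sigma\colon[0,f]\to X$ be the unit speed geodesic from $k$
to $g$. Convexity of $d$ gives
\[
\ddot f\geq\langle\nabla\dot g,\sigma'(f)\rangle-\langle\nabla\dot k,\sigma'(0)\rangle.
\]
This implies (2), and it implies (1) because $W\circ\sigma$ is convex. To
include the zeros of $f$, write the inequality as $\ddot f\geq-\eps$, and
choose $\psi$ with $\ddot\psi=\eps\geq0$. At a zero of $f$, the tangent line of
$\psi$ supports $f+\psi$ from below. So $f+\psi$ has a local supporting line at
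every point, and it is convex. Finally, a convex function which tends to $0$ at
$+\infty$ is non-increasing.
\end{proof}

\section{The Riemann-Hilbert-Birkhoff problem of the $tt^*$ equations}\label{sec3}

\subsection{The boundary value problem and the Fredholm alternative}
Let $\Pi_\pm$ be the upper and lower half-planes in the variable $\zeta$, and
$\overline\Pi_\pm$ their closures in $\Pb^1$. For $S\in\Nn$ and $r=e^x$ set
\[
\La(\zeta):=r\,(\zeta^{-1}U+\zeta\overline U),\qquad
J(\zeta):=\begin{cases}e^{\La}S\,e^{-\La},&\zeta>0,\\
e^{\La}S^Te^{-\La},&\zeta<0.\end{cases}
\]
By \eqref{order}, the function $J$ is smooth on the circle $\R\cup\{\infty\}$,
and $J-I$ vanishes to infinite order at $0$ and $\infty$. Moreover $\det J=1$.
The following problem goes back to \cite{Dub93}.

\begin{prob}[{Problem $\Pp[x,S]$}]
Find matrix functions $G_\pm$, holomorphic on $\Pi_\pm$ and continuous on
$\overline\Pi_\pm$, such that $G_+=G_-J$ on $\R$ and $G_\pm(0)=I$.
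\end{prob}

A \emph{null vector} of $\Pp[x,S]$ is a pair of row vector functions $y_\pm$,
with the same regularity, such that $y_+=y_-J$ and $y_\pm(0)=0$.

\begin{prop}\label{fred}$\quad$
\begin{enumerate}
\item Solutions and null vectors are smooth on $\overline\Pi_\pm$. A solution
is unique and invertible.
\item $\Pp[x,S]$ is solvable if and only if it has no non-zero null vector.
\item Solvability is an open condition on $(x,S)$, and the solution depends
smoothly on $(x,S)$.
\item If $S$ stays in a bounded set, $\Pp[x,S]$ is solvable for all large $x$,
and $G_\pm\to I$ uniformly as $x\to+\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Birkhoff's factorization theorem for smooth loops \cite[\S8.1]{PS86}.
The loop $J$ defines a bundle $\bigoplus\mathcal O(k_i)$ on $\Pb^1$, whose
sections are the pairs $y_\pm$ with $y_+=y_-J$. These sections are smooth up to
the contour. Since $\det J=1$, we have $\sum k_i=0$; in other words, the
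problem has index zero. If all $k_i$ vanish, evaluation at $\zeta=0$ is a
bijection from the sections to $\C^n$, and $\Pp[x,S]$ is solvable. Otherwise
some $k_i$ is positive, and a non-zero section vanishes at $0$.

By Liouville's theorem a solution has determinant $1$. It therefore trivializes
the bundle, and it is unique. This proves (1) and (2). The loops with all
$k_i=0$ form an open set, on which the factors depend smoothly on the loop.
This gives (3). It also gives (4), since $J\to I$ with all derivatives as
$x\to+\infty$.
\end{proof}

Let $\Omega(x_0)$ be the set of $S\in\Nn$ such that $\Pp[x,S]$ is solvable for
all $x\geq x_0$. It contains $I$, and it is open by Proposition \ref{fred}. For
$S\in\Omega(x_0)$ and $x\geq x_0$ put
\[
g(x;S):=G_\pm(\infty),\qquad Q(x;S):=\tfrac12\,\dot gg^{-1},\qquad
Y_\pm:=G_\pm e^\La.
\]

\begin{prop}[\cite{Dub93}]\label{lax}
The function $g(\cdot\,;S)$ is a massive solution. The matrices $Y_\pm$ solve
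\begin{equation}\label{sys}
\zeta\frac{\der Y}{\der\zeta}
=\big(-r\zeta^{-1}U-Q+r\zeta\,g\overline Ug^{-1}\big)Y,
\end{equation}
and the monodromy of this system is conjugate to $M(S)$.
\end{prop}
\begin{proof}
On the contour we have $J(-\zeta)^T=J(\zeta)=\overline{J(1/\zeta)}$. Uniqueness
gives
\begin{equation}\label{sym}
G_\mp(-\zeta)^{-T}=G_\pm(\zeta),\qquad
\overline{G_\pm(1/\overline\zeta)}=\overline g\,G_\pm(\zeta).
\end{equation}
At $\zeta=\infty$ these read $g^Tg=I=\overline gg$. So $g$ is Hermitian and
invertible. It tends to $I$ as $x\to+\infty$, hence it is positive.

The jumps of $Y_\pm$ are the constant matrices $S$ on $\R_{>0}$ and $S^T$ on
$\R_{<0}$. Thus a counterclockwise turn multiplies $Y_+$ on the right by
$M(S)$. Also, $\mathcal A:=\zeta\der_\zeta Y\cdot Y^{-1}$ and
$\mathcal B:=\dot YY^{-1}$ are holomorphic on $\C^*$. We compute
\begin{align*}
\mathcal B+\mathcal A&=(\dot G+\zeta\der_\zeta G)G^{-1}+2r\zeta\,G\overline UG^{-1}
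=2r\zeta\,g\overline Ug^{-1},\\
\mathcal B-\mathcal A&=(\dot G-\zeta\der_\zeta G)G^{-1}+2r\zeta^{-1}GUG^{-1}
=2Q+2r\zeta^{-1}U.
\end{align*}
In each line, the last equality follows from Liouville's theorem and the
behaviour at $0$ and $\infty$. This proves \eqref{sys}. The constant term of
$\dot{\mathcal A}-\zeta\der_\zeta\mathcal B=[\mathcal B,\mathcal A]$ is
$\dot Q=2r^2[g\overline Ug^{-1},U]$, which is \eqref{tt}.
\end{proof}

\subsection{The Dirichlet problem}
We recall a classical fact on irregular singularities, see e.g.\ \cite{Sib90}.
Consider a system of the form \eqref{sys} in which $Q$ has zero diagonal. This
holds for every curve in $X$, since $Q$ is then skew-symmetric. Under
assumption \eqref{order}, the system has unique solutions $Y_\pm$ such that
$Y_\pm e^{-\La}\to I$ as $\zeta\to0$ in $\overline\Pi_\pm$. They depend
continuously on $(g,Q)$. We call them the \emph{canonical solutions}.

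\begin{thm}\label{dir}
For every $x_0$, the map $\Phi_{x_0}\colon\Omega(x_0)\to X$,
$S\mapsto g(x_0;S)$, is a homeomorphism. Every massive solution on
$[x_0,\infty)$ equals $g(\cdot\,;S)$ for a unique $S\in\Omega(x_0)$.
\end{thm}
\begin{proof}
By Lemma \ref{comp}, a massive solution is determined by its value at $x_0$.
In turn it determines the system \eqref{sys}, the canonical solutions, and
$S=Y_-^{-1}Y_+|_{\R_{>0}}$. So the continuous map $\Phi_{x_0}$ is injective. By
invariance of domain it is open. Since $X$ is connected, it remains to show
that the image is closed.

Assume that $g(x_0;S_m)$ converges. By Lemma \ref{comp}, the solutions
$g_m:=g(\cdot\,;S_m)$ converge uniformly on $[x_0,\infty)$ to a curve $g$. By
\eqref{tt}, the functions $Q_m-Q_m(x_0)$ converge locally uniformly. In the
identity
\[
g_m(x_0+1)-g_m(x_0)=2Q_m(x_0)\int_{x_0}^{x_0+1}g_m\,dx
+2\int_{x_0}^{x_0+1}\big(Q_m-Q_m(x_0)\big)g_m\,dx
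\]
the first integral has a positive definite limit. Hence $Q_m(x_0)$ converges.

For each $x\geq x_0$ the coefficients of \eqref{sys} therefore converge, and so
do the canonical solutions. In particular $S_m$ tends to some $S\in\Nn$. The
limits $G_\pm=Y_\pm e^{-\La}$ have the jump prescribed by $S$, and they are
continuous at $0$ with value $I$. They satisfy the second identity in
\eqref{sym}, so they are continuous at $\infty$ with value $g(x)$. Thus
$S\in\Omega(x_0)$ and $\Phi_{x_0}(S)=g(x_0)$.
\end{proof}

\section{Classification of global solutions}\label{sec4}

Set $\Gl:=\bigcap_{x_0}\Omega(x_0)$. By Theorem \ref{dir}, the map
$S\mapsto g(\cdot\,;S)$ is a bijection from $\Gl$ onto the set of global
solutions.

\begin{defn}
For $\xi\in\mathfrak p$, let $P_a$ be the orthogonal projector onto
$\ker(\xi-a)$. We say that $\xi$ is \emph{admissible} if $P_aUP_b=0$ whenever
$a>b+1$. The set of admissible matrices is denoted by $\Ad$.
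\end{defn}

If $\xi$ is admissible, so is $s\xi$ for $0\leq s\leq1$.

\begin{thm}\label{thglob}
The set $\Gl$ is compact, and the formula
\[
\xi(S):=\lim_{x\to-\infty}\frac{\log g(x;S)}{2x}
\]
defines a homeomorphism $\Gl\to\Ad$. Let $\al_1,\dots,\al_n$ be the eigenvalues
of $\xi(S)$. Then the eigenvalues of $Q(x;S)$ tend to the $\al_j$ as
$x\to-\infty$, and the eigenvalues of $M(S)$ are the numbers
$e^{-2\pi\ii\al_j}$.
\end{thm}

\begin{cor}\label{path}
The set $\Gl$ is a contractible subset of $\Tn$. For $S\in\Gl$, the path
$S_s:=\xi^{-1}(s\,\xi(S))$, $0\leq s\leq1$, joins $I$ to $S$, and $M(S_s)$ has
eigenvalues $e^{-2\pi\ii s\al_j}$.\qed
\end{cor}

The proof of the theorem needs two estimates.

\subsection{Behaviour at $r=0$}
The first one is a form of the Ahlfors-Schwarz lemma, compare
\cite[\S2]{Sim90}.

\begin{lem}\label{ahl}
There is a constant $K$, depending only on $\bm u$, with the following
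property. If $x<0$ and $g$ solves \eqref{newton} on $[2x,0]$, then
$e^{2x}W(g(x))\leq K/x^2$.
\end{lem}
\begin{proof}
Put $v(y):=2y+\log W(g(y))$. By Lemma \ref{lemW},
\[
\ddot v\geq4e^{2y}\,|\grad W|^2/W\geq4c^2e^v\qquad\text{wherever }W\geq W_0.
\]
Let $K_0:=\max\{W_0,1/(2c^2)\}$ and $\omega:=\pi/(2|x|)$. On $(2x,0)$ define
$b$ by $e^{b(y)}=K_0\,\omega^2/\sin^2(\omega y)$. Then
$\ddot b=2e^b/K_0\leq4c^2e^b$, and $e^b\geq K_0/y^2\geq W_0e^{2y}$.

The function $v-b$ tends to $-\infty$ at both ends of the interval. At a
positive maximum we would have $W\geq W_0$ and
$\ddot v\geq4c^2e^v>\ddot b$, a contradiction. So $v\leq b$, and we evaluate at
$y=x$.
\end{proof}

\begin{lem}\label{ray}
Let $g$ be a global solution. There exists $\xi\in\Ad$ such that
\begin{equation}\label{track}
d\big(g(x),e^{2(x+1)\xi}\big)\leq d(g(-1),I)+8K(1+\log|x|),\qquad x\leq-1.
\end{equation}
The eigenvalues of $Q(x)$ tend to those of $\xi$ as $x\to-\infty$.
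\end{lem}
\begin{proof}
By Lemmata \ref{lemW} and \ref{ahl}, $|\nabla\dot g(y)|\leq8K/y^2$ for $y<0$.
In particular $|\dot g|$ is bounded on $(-\infty,-1]$.

Fix $x_1\leq-1$. For $x_2<x_1$, let $\gm$ be the geodesic on $[x_2,x_1]$ which
agrees with $g$ at both ends. The Green function of this interval is at most
$\min\{x_1-x,x_1-y\}$. So Lemma \ref{comp}(2) gives
\begin{equation}\label{green}
d(g(x),\gm(x))\leq\int_{-\infty}^{x_1}\min\{x_1-x,\,x_1-y\}\,\frac{8K}{y^2}\,dy.
\end{equation}
These geodesics have bounded speed. Letting $x_2\to-\infty$ along a
subsequence, we obtain a geodesic ray $\gm_{x_1}$, possibly constant, which
starts from $g(x_1)$ and satisfies \eqref{green}.

There is $\xi\in\mathfrak p$ such that the ray $e^{2(x+1)\xi}$ stays within
distance $d(g(-1),I)$ of $\gm_{-1}$, see \cite[II.8]{BrH99}. Now \eqref{green}
gives \eqref{track}. The function $\log W$ is $2$-Lipschitz, so Lemma \ref{ahl}
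yields
\begin{equation}\label{Wray}
W(e^{2x\xi})=\sum_{a,b}e^{2|x|(a-b)}\|P_aUP_b\|^2\leq e^{2|x|+O(\log|x|)},
\qquad x\to-\infty.
\end{equation}
Hence $\xi$ is admissible.

Write $\gm_{x_1}(x)=g(x_1)^{1/2}e^{2(x-x_1)\xi_1}g(x_1)^{1/2}$, with $\xi_1$
Hermitian. The distance between $\gm_{x_1}(x)$ and $e^{2x\xi}$ is $o(|x|)$.
Comparing the growth rates of their eigenvalues, we see that $\xi_1$ and $\xi$
have the same spectrum. Next divide \eqref{green} by $x_1-x$, and let
$x\to x_1$. This gives $\|Q_g(x_1)-\xi_1\|\leq4K/|x_1|$, where
\[
Q_g:=g^{-1/2}Qg^{1/2}=\tfrac12\,g^{-1/2}\dot gg^{-1/2}.
\]
The last assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thglob}}
We proceed in four steps.

\smallskip
\noindent{\bf Step 1: compactness.} For $x<0$ put
$C_x:=\Phi_x^{-1}\big(\{W\leq Ke^{-2x}/x^2\}\big)$. This is a compact subset of
$\Omega(x)$, by Theorem \ref{dir} and Lemma \ref{lemW}(3). It contains
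$\Omega(2x)$, by Lemma \ref{ahl}. Therefore $\Gl=\bigcap_{x<0}C_x$ is compact.

\smallskip
\noindent{\bf Step 2: the map $\xi$.} The right-hand side of \eqref{track} is
$O(\log|x|)$ uniformly on $\Gl$, and $\log$ is $1$-Lipschitz. So
$\log g(x;S)/(2x+2)$ converges uniformly to the matrix $\xi$ of Lemma
\ref{ray}. Thus $\xi\colon\Gl\to\Ad$ is well defined and continuous.

If $\xi(S)=\xi(S')$, the distance between the two solutions is convex, is
$o(|x|)$ at $-\infty$, and tends to $0$ at $+\infty$. Hence it vanishes, and
$S=S'$.

\smallskip
\noindent{\bf Step 3: surjectivity.} The image is closed. So it suffices to
reach $\xi=s\xi_0$, with $\xi_0\in\Ad$ and $0\leq s<1$. Put $k(x):=e^{2x\xi}$.
The equality in \eqref{Wray} gives
\[
\eps(x):=4e^{2x}|\grad W(k(x))|\leq8e^{2x}W(k(x))=O(e^{2(1-s)x}),\qquad x\leq0.
\]
For $L\geq2$ let $S_L:=\Phi_{-L}^{-1}(k(-L))$ and $f_L:=d(g(\cdot\,;S_L),k)$.
We have $f_L(-L)=0$. Since $S_L\in C_{-1}$, we also have $f_L(-1)\leq C$, with
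$C$ independent of $L$. By Lemma \ref{comp}(1), $\ddot f_L\geq-\eps$. Hence
\[
f_L(x)\leq C+\int_{-\infty}^{-1}|y|\,\eps(y)\,dy,\qquad-L\leq x\leq-1.
\]
For each $x<0$, the matrix $S_L$ belongs to $C_x$ once $L\geq2|x|$. So a
subsequence converges to some $S\in\Gl$. The distance $d(g(x;S),k(x))$ is
bounded for $x\leq-1$, and therefore $\xi(S)=\xi$. A continuous bijection from
a compact space onto $\Ad$ is a homeomorphism.

\smallskip
\noindent{\bf Step 4: monodromy.} After conjugation by $g^{1/2}$, the
coefficient of \eqref{sys} is $-r\zeta^{-1}U_g-Q_g+r\zeta U_g^*$. As
$x\to-\infty$ we have $r\|U_g\|\to0$, by Lemma \ref{ahl}. The Hermitian matrix
$Q_g$ stays bounded, and its eigenvalues tend to the $\al_j$. So the monodromy
along $|\zeta|=1$ is $e^{-2\pi\ii Q_g}+o(1)$. Its characteristic polynomial is
that of $M(S)$ for every $x$, and we pass to the limit.\qed

\begin{rem}
Let $\pm\al$, with $\al\geq0$, be the extreme eigenvalues of $\xi$. For $n=2$
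admissibility means $\al\leq\frac12$. We get $|S_{12}|=2\sin\pi\al\leq2$, in
agreement with \cite{MTW77}. For $n=3$, every $\xi$ with $\al\leq\frac12$ is
admissible. For $\frac12<\al\leq1$ the extreme eigenvectors must satisfy
$w^Tw=w^TUw=0$, and larger values of $\al$ are excluded. So $\Gl$ is a closed
ball with four segments attached. In particular it is much smaller than
$\mathcal T_3$, which is unbounded.
\end{rem}

\section{Connectedness of the Cecotti-Vafa set}\label{sec5}

We now come to the main result.

\begin{thm}\label{thconn}
For every $n\geq1$, the set $\Tn$ is path connected.
\end{thm}

In view of Corollary \ref{path}, our aim is to move an arbitrary point of $\Tn$
into $\Gl$. In this section $n\geq3$, and we take $u_1<\dots<u_n$ real.

\subsection{Reduction to monodromy of finite order}

\begin{lem}\label{finite}
Every point of $\Tn$ is joined, inside $\Tn$, to a matrix $S$ such that $M(S)$
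has finite order and $S+S^T$ is non-degenerate.
\end{lem}
\begin{proof}
A real matrix $B$ with positive leading principal minors factors as
$B=B_-\Delta B_+$. Here $B_-$ and $B_+$ are unipotent, lower and upper
triangular, and $\Delta$ is diagonal and positive. With
$P:=B_-^{-T}\Delta^{-1/2}$ we have $P^TBP\in\Nn$. This matrix depends
continuously on $B$, and it equals $B$ if $B\in\Nn$. Congruence preserves the
conjugacy class of $M(B)=B^{-1}B^T$. It is therefore enough to make small
deformations of the bilinear form $B$, in any basis, which keep the spectrum of
$M(B)$ on the unit circle.

The form $B$ is the orthogonal sum of its restrictions to the generalized
$(-1)$-eigenspace of $M(B)$ and to the sum of the other generalized
eigenspaces. On the first summand the skew part of $B$ is non-degenerate. On
the second one the symmetric part is non-degenerate. Call this part $B_0$, and
write $B=B_0(1+A)$ on each summand. Then $A$ lies in the symplectic or
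orthogonal Lie algebra of $B_0$, and $M(B)=\pm(1+A)^{-1}(1-A)$. The spectrum of
$M(B)$ is on the unit circle if and only if that of $A$ is purely imaginary.

Let $A=A_s+\mathsf e$ be the Jordan decomposition. If $\mathsf e\neq0$,
complete it to an $\mathfrak{sl}_2$-triple $(\mathsf e,\mathsf h,\mathsf f)$ in
the centralizer of $A_s$. For $t>0$ the element $\mathsf e-t\mathsf f$ is
conjugate to $\sqrt t\,(\mathsf e-\mathsf f)$. So $A-t\mathsf f$ is semisimple,
with purely imaginary spectrum.

After this deformation, $B$ is an orthogonal sum of forms $(\pm1)$ and
$\left(\begin{smallmatrix}\cos\phi&\sin\phi\\-\sin\phi&\cos\phi\end{smallmatrix}\right)$.
The monodromy of the latter has eigenvalues $e^{\pm2\ii\phi}$. We move each
$\phi$ to a nearby rational multiple of $\pi$ with $\cos\phi\neq0$.
\end{proof}

\subsection{Deformation to a variation of Hodge structure}
Let $S$ be as in Lemma \ref{finite}, and choose $m\geq3$ with $(-M(S))^m=I$.
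Give $\Pb^1$, with coordinate $\la$, cone points of order $2$ at the $u_k$ and
a cone point of order $m$ at $\infty$. This is a compact hyperbolic orbifold
$\Sigma=\Gamma\backslash\mathbb D$, with
\[
\Gamma=\langle\gm_1,\dots,\gm_n\mid\gm_k^2=(\gm_1\cdots\gm_n)^m=1\rangle.
\]
The base point is in the lower half-plane, and $\gm_k$ leaves this half-plane
only to go around $u_k$. Let $\mathsf L$ be the real orthogonal group of
$S+S^T$. By \eqref{cox}, the rule $\gm_k\mapsto s_k$ defines a representation
$\rho_S\colon\Gamma\to\mathsf L$. It gives a flat bundle $(E,D)$ on $\Sigma$,
with a flat bilinear form.

A positive metric $h$ on $E$, compatible with this form, is the same as an
equivariant map from $\mathbb D$ to the symmetric space of $\mathsf L$. Write
$D=D_h+\Psi$, where $D_h$ preserves $h$ and $\Psi$ is $h$-symmetric. Flatness
implies $D_h\Psi=0$. The energy of $h$ is $\int_\Sigma|\Psi|^2$, and $h$ is
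harmonic if $D_h{*\Psi}=0$. On $E_\C$ we write $\Psi=\theta+\theta^\dagger$,
with $\theta$ of type $(1,0)$. For harmonic $h$ we have
$D_h\theta=D_h\theta^\dagger=0$.

\begin{defn}\label{hodge}
We say that $S$ is \emph{of Hodge type} if $E$ has a harmonic metric $h$ and a
real $D_h$-parallel endomorphism $\chi$, skew for both $h$ and
$(\cdot,\cdot)$, such that $N:=\ii\chi$ has integer eigenvalues and
$[N,\theta]=-\theta$.
\end{defn}

\begin{prop}\label{deform}
A matrix $S$ as in Lemma \ref{finite} is joined, inside $\Tn$, either to a
decomposable matrix or to a matrix of Hodge type.
\end{prop}
\begin{proof}
Let $\mathcal R$ be the connected component of $\rho_S$ in
$\Hom(\Gamma,\mathsf L)$. It is semi-algebraic, hence path connected.
Representations of finite groups are rigid. So, for $\rho\in\mathcal R$, the
element $\rho(\gm_k)$ is the reflection in a vector $v_k$ with $(v_k,v_k)=2$,
and $\rho(\gm_1\cdots\gm_n)$ is conjugate to $-M(S)$. The latter fixes no
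non-zero vector, so the $v_k$ form a basis.

Along a path in $\mathcal R$ we choose the $v_k$ continuously. By \eqref{cox},
their Gram matrices give a path in $\Tn$. If we never meet a decomposable
matrix, every $\rho\in\mathcal R$ is irreducible over $\C$. Assume this from
now on.

\smallskip
\noindent{\bf Step 1: a minimum of the energy.} By \cite{Don87,Cor88}, each
$\rho\in\mathcal R$ has an equivariant harmonic map, and it minimizes the
energy among equivariant maps. (To handle the torsion, pass to a torsion-free
normal subgroup of finite index and take a centre of mass.) Choose
$\rho_j\in\mathcal R$, with harmonic maps $f_j$, whose energies tend to the
infimum over $\mathcal R$. The $f_j$ are uniformly Lipschitz, by the Bochner
formula \cite{ES64}.

Conjugating by the identity component of $\mathsf L$, we may assume that the
$f_j$ all agree at one point. Then a subsequence of $(\rho_j,f_j)$ converges.
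By lower semicontinuity, the limit $(\rho,h)$ minimizes the energy among all
pairs with $\rho\in\mathcal R$. In particular $h$ is harmonic.

\smallskip
\noindent{\bf Step 2: first variation.} Irreducibility gives
$H^0(\Sigma,\mathfrak{so}(E))=0$. By duality, $H^2(\Sigma,\mathfrak{so}(E))=0$.
Hence every class in $H^1(\Sigma,\mathfrak{so}(E))$ is tangent to a curve in
$\mathcal R$ \cite{Wei64}. Realize the curve by flat connections
$D+t\beta+O(t^2)$ preserving the bilinear form, and keep $h$ fixed. The
derivative of the energy is $2\int\tr(\beta\wedge*\Psi)$, and it must vanish.

Now $D{*\Psi}=D_h{*\Psi}+[\Psi\wedge*\Psi]=0$. By Poincar\'e duality,
$*\Psi=D(\chi+\chi')$ for sections $\chi,\chi'$ of $\mathfrak{so}(E)$, which
are $h$-skew and $h$-symmetric respectively. That is,
\[
D_h\chi'+[\Psi,\chi]=*\Psi,\qquad D_h\chi+[\Psi,\chi']=0.
\]
In terms of $L^2$ products we obtain
\[
\|D_h\chi'\|^2+\|[\Psi,\chi']\|^2=\langle*\Psi,D_h\chi'\rangle
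-\big(\langle[\Psi,\chi],D_h\chi'\rangle+\langle D_h\chi,[\Psi,\chi']\rangle\big).
\]
The first term on the right vanishes because $D_h\Psi=0$. Since
$\operatorname{ad}\Psi$ is self-adjoint and $D_h{*\Psi}=0$, the bracket is the
integral of the divergence of the $1$-form $h(\chi,[\Psi,\chi'])$. So it
vanishes too. We conclude that $D_h\chi=0$ and $[\Psi,\chi]=*\Psi$. As
$*\theta=-\ii\,\theta$, this gives $[N,\theta]=-\theta$.

\smallskip
\noindent{\bf Step 3: integrality.} The eigenvalues of $N$ are real and
constant. The sum of the eigenbundles whose eigenvalues lie in a given class
modulo $\Z$ is preserved by $D$. By irreducibility only one class occurs. At
the cone point $u_k$, the endomorphism $N$ commutes with the local reflection,
so its root $v_k$ is an eigenvector. Since $N$ is skew and $(v_k,v_k)\neq0$, we
have $Nv_k=0$ there. So the class is $\Z$.
\end{proof}

\subsection{A vanishing lemma}
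Let $S$ be of Hodge type. Denote by $\pi_p$ the projector of $E_\C$ onto
$E^p:=\ker(N-p)$. The bundles $E^p$ and $E^{p'}$ are orthogonal for
$(\cdot,\cdot)$ unless $p+p'=0$. Complex conjugation exchanges $E^p$ and
$E^{-p}$.

We regard $e_1,\dots,e_n$ as a flat frame on the lower half-plane. Put
$I_k:=(u_k,u_{k+1})$ for $0\leq k\leq n$, with $u_0=-\infty$ and
$u_{n+1}=+\infty$. Let $v_k$ be the flat section on the upper half-plane which
continues $e_k$ across $I_k$. Then $v_k$ continues $-e_k$ across $I_{k-1}$.

The continuations of $e_j$ across $I_k$ and across $I_{k-1}$ differ by
$(e_j,e_k)v_k$, because $s_ke_j=e_j-(e_j,e_k)e_k$. By induction on $|j-k|$,
along $I_k$ we have
\begin{equation}\label{glue}
e_j=\sum_{i=j}^kS_{ji}v_i\quad(j\leq k),\qquad\quad
e_j=-\sum_{i=k+1}^jS_{ij}v_i\quad(j>k).
\end{equation}
In particular the $v_i$ form a frame. Both frames have bounded $h$-norm, since
each closed half-plane lifts to a compact polygon in $\mathbb D$.

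\begin{lem}\label{ord}
For $p\neq0$, the norms of $\pi_pe_i$ and $\pi_pv_i$ are
$O(|\la-u_i|^{|p|-1/2})$ as $\la\to u_i$.
\end{lem}
\begin{proof}
Use the uniformizer $w$, with $w^2=\la-u_i$, and trivialize $E$ by flat
sections on a small $w$-disc. There $e_i$ and $v_i$ are, up to sign, the same
constant vector. As in Step 3 above, it lies in $E^0$ at $w=0$. The bundles
$F^q:=\bigoplus_{p\geq q}E^p$ are holomorphic, and they satisfy
$\der_wF^q\subseteq F^{q-1}$ and $F^q(-w)=s_iF^q(w)$.

Call a holomorphic section $\sigma$ \emph{even} if $\sigma(-w)=s_i\sigma(w)$.
For $q\geq1$ the fibre $F^q(0)$ is orthogonal to $e_i$, hence fixed by $s_i$.
By averaging, $F^q$ has a frame of even sections near $w=0$. We claim that
$(e_i,\sigma)=O(w^{2q-1})$ for every even section $\sigma$ of $F^q$.

The function $(e_i,\sigma)$ is odd, which settles the case $q=1$. Let $q\geq2$.
The vector $\der_w\sigma(0)$ is a multiple of $e_i$ and lies in $F^{q-1}(0)$,
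so it is zero. Hence $w^{-1}\der_w\sigma$ is an even section of $F^{q-1}$. By
induction $\der_w(e_i,\sigma)=O(w^{2q-2})$, and the claim follows.

This proves the lemma for $p=-q<0$. For $p>0$ we use complex conjugation.
\end{proof}

\begin{thm}\label{vanish}
If $S$ is of Hodge type, then $S\in\Gl$.
\end{thm}
\begin{proof}
Fix $r=e^x>0$, and let $y_\pm$ be a null vector of $\Pp[x,S]$. By Proposition
\ref{fred} it suffices to show that $y_\pm=0$. Note that
$|y_\pm(\zeta)|\leq C\min\{|\zeta|,1\}$.

\smallskip
\noindent{\bf Step 1: a Laplace transform.} Put
$\eta_\pm:=y_\pm e^\La$ and
$\kappa:=e^{-r(\la/\zeta+\overline\la\zeta)}$. The $i$-th component satisfies
\[
\eta_{\pm,i}\,\kappa=y_{\pm,i}
\exp\Big(-r\,\frac{\la-u_i}{\zeta}-r\,(\overline\la-u_i)\,\zeta\Big).
\]
It decays exponentially at both ends of the ray $\ell_i:=(\la-u_i)\R_{>0}$,
and of every ray in $\overline\Pi_\pm$ at an angle less than $\pi/2$ from
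$\ell_i$. For $j\in\Z$ define sections of $E_\C$ by
\[
\varphi_j(\la):=\begin{cases}
\displaystyle\sum_i\int_{\ell_i}\eta_{+,i}\,\kappa\,\zeta^{N+j-1/2}\,v_i\,
\frac{d\zeta}\zeta,&\operatorname{Im}\la>0,\\[4mm]
\displaystyle\sum_i\int_{\ell_i}\eta_{-,i}\,\kappa\,\zeta^{N+j-1/2}\,e_i\,
\frac{d\zeta}\zeta,&\operatorname{Im}\la<0.
\end{cases}
\]
We take $\arg\zeta\in[0,\pi]$ in the first line and $\arg\zeta\in[-\pi,0]$ in
the second.

For $\operatorname{Re}\la\in I_k$ we may rotate $\ell_i$ to $\R_{>0}$ if
$i\leq k$, and to $\R_{<0}$ if $i>k$. We have $\eta_+=\eta_-S$ on $\R_{>0}$ and
$\eta_+=\eta_-S^T$ on $\R_{<0}$. Together with \eqref{glue} this gives
\[
\sum_{i\leq k}\eta_{+,i}v_i=\sum_{i\leq k}\eta_{-,i}e_i\ \text{ on }\R_{>0},
\qquad
\sum_{i>k}\eta_{+,i}v_i=-\sum_{i>k}\eta_{-,i}e_i\ \text{ on }\R_{<0}.
\]
The minus sign is cancelled by the jump of $\zeta^{-1/2}$ along $\R_{<0}$,
while $\zeta^N$ has no jump. So near $I_k$ the two formulas are given by the
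same integrals. Hence $\varphi_j$ is a smooth section on
$\C\setminus\{u_1,\dots,u_n\}$.

\smallskip
\noindent{\bf Step 2: subharmonicity.} Write $\theta=\vartheta\,d\la$ and
$\Theta:=r+\vartheta$. Let $\nabla_\la,\nabla_{\overline\la}$ be the components
of $D_h$. Locally the rays can be kept fixed, and we may differentiate under
the integral sign. Since $N$ is parallel and
$\zeta^N\vartheta=\zeta^{-1}\vartheta\zeta^N$, we find
\begin{equation}\label{dirac}
\nabla_\la\varphi_j=-\Theta\,\varphi_{j-1},\qquad
\nabla_{\overline\la}\varphi_j=-\Theta^\dagger\varphi_{j+1}.
\end{equation}
As $\nabla_{\overline\la}\Theta=0=\nabla_\la\Theta^\dagger$, it follows that
\[
\der_\la\der_{\overline\la}|\varphi_0|^2=|\nabla_\la\varphi_0|^2
+|\nabla_{\overline\la}\varphi_0|^2+|\Theta\varphi_0|^2
+|\Theta^\dagger\varphi_0|^2\geq0.
\]

\smallskip
\noindent{\bf Step 3: bounds.} Put $\del:=|\la-u_i|$. The $E^p$-component of
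the $i$-th term of $\varphi_0$ is bounded by $C|\pi_pv_i|$, or by
$C|\pi_pe_i|$, times
\[
\int_0^\infty t^{p-1/2}\min\{t,1\}\,e^{-r\del(t+1/t)}\,\frac{dt}t.
\]
This integral tends to $0$ as $\del\to\infty$. As $\del\to0$ it is bounded if
$p=0$, and it is $O(\del^{-|p|+1/2})$ if $p\neq0$. By Lemma \ref{ord}, the
subharmonic function $|\varphi_0|^2$ is bounded near the points $u_i$. It tends
to $0$ at infinity. By the maximum principle $\varphi_0=0$.

\smallskip
\noindent{\bf Step 4: conclusion.} The endomorphism $\vartheta$ is nilpotent,
so $\Theta$ and $\Theta^\dagger$ are invertible. By \eqref{dirac}, all the
$\varphi_j$ vanish. Fix $\la$ in the upper half-plane. Then
\[
0=\sum_p\pi_p\varphi_{j-p}
=\sum_i\Big(\int_{\ell_i}\eta_{+,i}\,\kappa\,\zeta^{j-1/2}\frac{d\zeta}\zeta\Big)v_i,
\qquad j\in\Z.
\]
The $v_i$ are independent. So all the moments of the exponentially decaying
function $\zeta^{-3/2}\eta_{+,i}\,\kappa$ on $\ell_i$ vanish, and this function
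is zero. Thus $y_+=0$, and then $y_-=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thconn}}
We show, by induction on $n$, that every $S\in\Tn$ is joined to $I$. The set
$\mathcal T_1$ is a point, and $\mathcal T_2=\{|S_{12}|\leq2\}$ is an interval.

Let $n\geq3$. By Lemma \ref{finite} and Proposition \ref{deform}, we may assume
that $S$ is decomposable or of Hodge type. In the first case the blocks of $S$
belong to sets $\mathcal T_{n'}$ with $n'<n$, and we deform them separately. In
the second case $S\in\Gl$ by Theorem \ref{vanish}, and Corollary \ref{path}
provides the path.\qed

\section{Application to Landau-Ginzburg models and singularities}\label{sec6}

\subsection{Tame functions}
Let $f$ be a cohomologically tame function on a smooth affine variety. Assume
that it has $n$ critical points, all non-degenerate, with distinct critical
values. A distinguished basis of Lefschetz thimbles gives an integral Stokes
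matrix $S\in\Nn$. Let $\al_1,\dots,\al_n$ be the spectrum of $f$ at infinity,
shifted so as to be symmetric about $0$. We use the following result.

\begin{thm}[{\cite[Th.\,4.10]{Sab08}, \cite[Th.\,7.1]{Sab10}}]\label{sab}
For every $r>0$, the twistor structure defined by the Brieskorn lattice of
$rf$ is pure and polarized. As $r\to0$, the eigenvalues of its new
supersymmetric index tend to $\al_1,\dots,\al_n$.
\end{thm}

In the present semisimple situation, purity is the solvability of $\Pp[x,S]$,
where $\bm u$ is the vector of critical values, rotated so that \eqref{order}
holds. The index is the matrix $Q$, up to sign. For this dictionary see
\cite{Dub93} and \cite[\S10]{HS07}.

\begin{cor}\label{corLG}
There is a path $(S_s)_{0\leq s\leq1}$ in $\Tn$, from $I$ to $S$, such that the
eigenvalues of $S_s^{-1}S_s^T$ are $e^{-2\pi\ii s\al_1},\dots,e^{-2\pi\ii s\al_n}$.
\end{cor}
\begin{proof}
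For the Stokes matrix attached to the real direction, Theorem \ref{sab} gives
$S\in\Gl$. By Theorem \ref{thglob}, the eigenvalues of $\xi(S)$ are the
$\al_j$. So Corollary \ref{path} applies.

Other distinguished bases are reached by braid moves and sign changes. Other
conventions replace $S$ by its inverse, or by its reflection in the
antidiagonal. All these operations are homeomorphisms of $\Nn$ which fix $I$
and preserve the spectrum of $M$. They carry the path along.
\end{proof}

\subsection{Quasi-homogeneous singularities}

\begin{cor}\label{corqh}
The conclusion of Corollary \ref{corLG} holds for the Stokes matrix of any
distinguished basis of a quasi-homogeneous isolated hypersurface singularity,
the $\al_j$ being its spectral numbers shifted so as to be symmetric about $0$.
\end{cor}
\begin{proof}
Let $f$ be the defining polynomial, with weights in $(0,\frac12]$. For a linear
form $\ell$, the polynomial $f+\ell$ is tame and has total Milnor number $n$.
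Its spectrum at infinity is the spectrum of the singularity \cite{NS99}. For
generic $\ell$ the critical points are non-degenerate. The critical values are
then distinct for generic $\ell$, because their differentials with respect to
$\ell$ are the critical points themselves. For small $\ell$ we obtain a
Morsification of $f$, and Corollary \ref{corLG} applies.
\end{proof}

\begin{rem}
We have produced one path which returns the spectrum. We do not claim that
every path does, since the continuation of the exponents is ambiguous where
eigenvalues collide. The finer conjectures of \cite{BH20}, on the strata of
$\Tn$, are not settled here. For a singularity which is not quasi-homogeneous,
Theorem \ref{thconn} joins its Stokes matrices to $I$, but it does not identify
the resulting exponents with the spectrum.
\end{rem}

\end{document}
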